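\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Willmore surfaces with arbitrary conformal structure]{Willmore surfaces in $\SSS^3$ with arbitrary conformal structure}
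\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed surface with a conformal structure, orientable or not, admits a conformal Willmore immersion into $\SSS^3$. One can prescribe the regular homotopy class, and also the energy $4\pi n$ for any integer $n\geq 36(3-\chi)$, where $\chi$ is the Euler characteristic. The immersions come from complete minimal surfaces in $\R^3$ with embedded planar ends. We obtain these by a complex orthogonal dressing of surfaces with ends of high multiplicity. The same method determines the energies of all Willmore projective planes in $\SSS^3$: they are the numbers $4\pi n$ with $n=3$ or $n\geq5$. We also show that any two conformal structures on a closed orientable surface are joined by a Willmore deformation.
\end{abstract}
\maketitle

\section{Introduction}

Willmore surfaces in $\SSS^3$ are the critical points of the conformally invariant energy $W(y)=\int_M(H^2+1)\,\dd M$. A basic existence problem asks which conformal structures on a closed surface $M$ are induced by Willmore immersions. Without the Willmore equation, every compact Riemann surface occurs, by Garsia's theorem \cite{Garsia}. In $\SSS^4$ every compact Riemann surface occurs even as a minimal surface, by a theorem of Bryant \cite{Br82} (see also \cite{AFL}). Branch points must be excluded, since any meromorphic function gives a branched solution.

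In $\SSS^3$ much less is known. Bryant \cite{Br84} showed that a complete minimal surface in $\R^3$ of finite total curvature with $n$ embedded planar ends closes up to a Willmore surface of energy $4\pi n$, and that all Willmore spheres arise in this way. There are projective planes of this kind \cite{Br88,Kusner}, and also tori and Klein bottles \cite{Costa,KS,BT}. In particular, the tori of Costa and of Kusner and Schmitt have varying conformal type. In higher genus one has the minimal surfaces of $\SSS^3$, beginning with those of Lawson \cite{Lawson}, and the minimizers of $W$ \cite{Simon,BK}. Their conformal structures cannot be prescribed. One can also minimize $W$ within a conformal class \cite{KuSch,KL,Riviere}. The minimizer then satisfies an equation with a Lagrange multiplier, and branch points are ruled out only below $8\pi$. Finally, every punctured compact Riemann surface is a complete minimal surface in $\R^3$ of finite total curvature \cite{Pirola,AL}. These constructions allow ends of high multiplicity, which become branch points in $\SSS^3$.

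In this paper we solve the problem for all closed surfaces. The guiding idea is taken from C.~P.~Wang and P.~Wang \cite{WW}. They describe a surface by null holomorphic data together with a constant vector $\mathbf v$. A complex orthogonal transformation keeps the data null but moves $\mathbf v$, and so changes the real geometry. In this way they dress known minimal surfaces in $\SSS^4$ into new ones in $\hh^4$. In our setting the data form a null curve in the complex quadric $Q^3$, and the ends of the minimal surface are the points where the curve meets $\mathbf v^\perp$. This description, with its action of $O(5,\C)$, is due to Bryant \cite{Br88,BrNotes}.

Our key observation is that certain ends of arbitrarily high multiplicity are unbranched points of the curve in $Q^3$. They only record a high order contact with $\mathbf v^\perp$. With two such ends at fixed points, the period problem is a system of quadrics of large rank. We solve it in that position, and then a dressing splits the two ends into embedded planar ends.

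\begin{theorem}[See Theorem \ref{th-main}]\label{th-A}
Let $M$ be a closed connected surface with a conformal structure, and let $n\geq36(3-\chi(M))$ be an integer. Then every immersion of $M$ into $\R^3\subset\SSS^3$ is regularly homotopic to a conformal Willmore immersion $y$ with $W(y)=4\pi n$. Moreover, $y$ is M\"obius equivalent to the compactification of a complete minimal surface with $n$ embedded planar ends.
\end{theorem}

To our knowledge, even the existence of a Willmore immersion in each conformal class is new for every genus $g\geq2$.

The dressing can also be used backwards, to merge planar ends. This gives a sharp result for the projective plane. Recall that the energies of Willmore spheres in $\SSS^3$ are the numbers $4\pi n$ with $n\geq1$ and $n\neq2,3,5,7$ \cite{Br84,Br88,BrNotes,PX,Heller}. For $\R P^2$, the least energy is $12\pi$, and every odd $n\geq3$ occurs \cite{Br88,Kusner}. We know of no earlier result deciding the even values $n\geq4$.

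\begin{theorem}[See Theorem \ref{th-rp2}]
The energies of the Willmore immersions $\R P^2\to\SSS^3$ are exactly the numbers $4\pi n$ with $n=3$ or $n\geq5$.
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item By Theorem \ref{th-A}, the Willmore surfaces of a single energy already realize the whole moduli space. So a bound on the energy of a Willmore surface gives no control of its conformal class. Such control is a hypothesis in the energy quantization theorem of \cite{BR}.
\item Our surfaces have a point of multiplicity $n$, so they are not embedded. We do not claim that the constant $36$ is optimal.
\end{enumerate}
\end{remark}

Section 2 collects the facts we need on null curves and spinors. Section 3 treats the dressing action and its effect on ends. In Section 4 we solve the period problem and prove Theorem \ref{th-A}. Section 5 is about spheres and projective planes. In Section 6 we construct Willmore deformations between conformal structures, and give applications in $\hh^3$ and $\SSS^4$. An appendix proves a lemma on real quadratic maps.

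\section{Willmore surfaces, null curves and spinors}

Throughout, $M$ is a closed connected surface with a conformal structure. If $M$ is orientable, we orient it and put $\Sigma=M$. Otherwise $\Sigma$ is the orientation cover, and $\mu$ is its antiholomorphic deck involution. The genus of $\Sigma$ is $g$, so $\chi(M)=2-2g$ in the first case and $\chi(M)=1-g$ in the second. For a function or form $\omega$ on $\Sigma$ we write $\omega^*=\overline{\mu^*\omega}$, entry by entry for matrices. All conditions that involve $\mu$ are to be ignored when $M$ is orientable.

\subsection{Null curves in $Q^3$ and Willmore surfaces in $\SSS^3$}

Let $\Sym$ be the space of complex symmetric $2\times2$ matrices. We identify it with $\C^3$ by
\[
F(Z)=\big(Z_{11}-Z_{22},\ i(Z_{11}+Z_{22}),\ 2Z_{12}\big),\qquad F(Z)\cdot F(Z)=-4\det Z.
\]
Put $\epsilon=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, so that $\adj Z=\epsilon Z\epsilon^t$. Then $\R^3$ corresponds to
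\[
\Sym_\R=\{Z\in\Sym\mid\bar Z=-\epsilon Z\epsilon^t\}.
\]
The action $Z\mapsto AZA^t$ on $\Sym_\R$ gives the double covering $SU(2)\to SO(3)$.

On $\C^5=\C\oplus\Sym\oplus\C$ we use the quadratic form
\[
\langle\xi,\xi\rangle=\det\Xi-\xi_0\xi_4,\qquad\xi=(\xi_0,\Xi,\xi_4).
\]
It defines the quadric $Q^3\subset\C P^4$. A \emph{null curve} is a non-constant meromorphic map $Z:\Sigma\to\Sym$ with $\det Z'=0$. It extends to a holomorphic map
\[
\gamma_Z=[1,Z,\det Z]:\Sigma\to Q^3,
\]
whose local lifts $\xi$ satisfy $\langle\xi,\xi\rangle=\langle\xi,\xi'\rangle=\langle\xi',\xi'\rangle=0$. The degree of $\gamma_Z$ is the degree of the polar divisor of $(1,Z,\det Z)$.

We say that $Z$ \emph{has planar ends} if all its poles are simple and $\dd Z$ has no zeros. We call $Z$ \emph{real} if $Z^*=-\epsilon Z\epsilon^t$, that is, if $F(Z)\circ\mu=\overline{F(Z)}$.

\begin{theorem}[Bryant \cite{Br84}]\label{th-bryant}\
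\begin{enumerate}
\item Let $Z$ be a null curve with planar ends and $d$ poles. Then $x=\re F(Z)$ is a complete conformal minimal immersion with $d$ embedded planar ends. It extends to a conformal Willmore immersion $\Sigma\to\SSS^3=\R^3\cup\{\infty\}$ of energy $4\pi d$.
\item Up to a M\"obius transformation, every Willmore immersion $S^2\to\SSS^3$ which is not totally umbilic arises in this way.
\end{enumerate}
\end{theorem}

The extension in (1) is explicit. For a local lift $\xi$ of $\gamma_Z$, put $G=F(\Xi)$. In the light cone model of $\SSS^3$,
\begin{equation}\label{eq-ext}
[1:x:|x|^2]=\Big[\,|\xi_0|^2:\ \re(\bar\xi_0G):\ \tfrac12|G|^2-2\re(\bar\xi_0\xi_4)\Big].
\end{equation}
At an end, $\xi_0$ is a local coordinate and $G$ is a non-zero null vector. Hence the right side is an immersion there. If $Z$ is real, then $x$ descends to $M$, where it has $d/2$ ends and energy $2\pi d$.

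\subsection{Spinors and regular homotopy}

We follow the spinor description of \cite{KS}. A \emph{spin bundle} is a holomorphic line bundle $S$ on $\Sigma$ with an isomorphism of $S^2$ onto the canonical bundle. Its degree is $g-1$. Its meromorphic sections are called \emph{spinors}. If $s=(s_1,s_2)^t\neq0$ is a pair of spinors and the matrix of $1$-forms $ss^t$ is exact, then any primitive $Z$ of $ss^t$ is a null curve.

For non-orientable $M$, a spin bundle is required to carry an antilinear bundle map $J$ over $\mu$ which acts on spinors and satisfies
\begin{equation}\label{eq-J}
J(\varphi\sigma)=\varphi^*J\sigma,\qquad J\sigma\,J\sigma'=-(\sigma\sigma')^*,\qquad J^2=-1.
\end{equation}
A pair $s$ is \emph{real} if $Js=\epsilon s$, that is, if $s_2=Js_1$. For a real pair, $Z\mapsto-\epsilon Z^*\epsilon^t$ is an involution on the set of primitives of $ss^t$. By averaging, if there is a primitive then there is a real one.

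The next lemma is a form of the known correspondence between spin structures and regular homotopy classes \cite{Pinkall,KS}.

\begin{lemma}\label{lem-spin}
For each immersion $f:M\to\R^3$ there is a spin bundle $S$ with the following property. Let $Z$ be a real null curve with planar ends, with $\dd Z=ss^t$ for a real pair $s$ of spinors of $S$. Translate $x=\re F(Z)$ so that it omits the origin. Then $y=-x/|x|^2:M\to\R^3$ is regularly homotopic to $f$.
\end{lemma}

\begin{proof}
By polar decomposition, $\dd f$ is homotopic through bundle monomorphisms to a conformal one, $\phi:TM\to\R^3$. On $\Sigma$ write $\phi=\re F(\Phi)$, where $\Phi$ is a $\Sym$-valued $(1,0)$-form of rank one. In each chart $\Phi=uu^t\dd z$, with $u$ unique up to sign. On overlaps these vectors differ by square roots of the derivatives of the coordinate changes. The square roots define $S$, and $\Phi=\sigma\sigma^t$ for a nowhere zero pair $\sigma$ of smooth sections.

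In the non-orientable case, the second equation in \eqref{eq-J} determines $J$ on each fibre up to sign. Since $\Phi^*=-\epsilon\Phi\epsilon^t$, we can fix the sign by $J\sigma=\epsilon\sigma$. Then $J$ is continuous and $J^2=-1$. It preserves holomorphic sections because it does so after squaring.

Write $\dd y=R\phi$ with $R:M\to\R^+\times SO(3)$. Let $M'$ be the complement of the ends. Over $M'$ we have $s=A\sigma$ for a unique map $A$ into $\R^+\cdot SU(2)$. As $\bar A\epsilon=\epsilon A$ and both pairs are real, $A\circ\mu=A$. Next, the differential of $x\mapsto-x/|x|^2$ is a positive multiple of the half-turn about $x/|x|$. This half-turn lifts to the unit quaternion $x/|x|$. So $R|_{M'}$ lifts to $\R^+\times SU(2)$.

Since $\pi_1(M')\to\pi_1(M)$ is onto, $R$ lifts on all of $M$. It is therefore null-homotopic, and the Smale--Hirsch theorem \cite{Hirsch} gives the regular homotopy.
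\end{proof}

Let $z$ be a coordinate centred at a point $q$. A spinor is \emph{planar at $q$} if it has the form
\[
\big(c+O(z^2)\big)\sqrt{\dd(1/z)},\qquad c\in\C.
\]
Here $c=0$ is allowed. A change of coordinate multiplies $\dd(1/z)$ by a function of the form $c'+O(z^2)$. So the condition is independent of $z$, and $J$ carries it from $q$ to $\mu(q)$.

A product of two planar spinors has no residue. Conversely, suppose that $\dd Z=ss^t$ and $Z$ has a simple pole at $q$. Write $s=(u/z+v+\cdots)\sqrt{\dd z}$ with $u\neq0$. The residue $uv^t+vu^t$ vanishes, so $v=0$. Thus $s_1$ and $s_2$ are planar at $q$.

\section{$O(5,\C)$-dressing actions on null curves}

In \cite[Section 5]{WW}, an isotropic minimal surface in $\SSS^4$ is given by meromorphic functions with $h_1'h_4'+(h_2')^2=0$. These form a null curve in $\C^3$, and the dressings used there to preserve minimality act on it by complex similarities. We need the whole conformal group of $\C^3$, as in \cite{Br88}.

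\subsection{Dressing actions}

\begin{definition}
Let $T\in O(5,\C)$ and $\mathbf v=T^{-1}(0,0,1)$. Let $Z$ be a null curve such that $\gamma_Z$ is not contained in $\mathbf v^\perp$. The dressed null curve $T\sharp Z$ is defined by $\gamma_{T\sharp Z}=T\circ\gamma_Z$.
\end{definition}

For $C\in\Sym$, the translation $Z\mapsto Z-C$ and the inversion $Z\mapsto Z^{-1}$ are given by the orthogonal maps
\[
\xi\mapsto\big(\xi_0,\ \Xi-\xi_0C,\ \xi_4-\tr(\Xi\adj C)+\xi_0\det C\big),\qquad\xi\mapsto(\xi_4,\adj\Xi,\xi_0).
\]
Let $T_C$ be their composition. Its vector is $\mathbf v=(1,C,\det C)$. If $\dd Z=ss^t$, then
\begin{equation}\label{eq-dress}
\hat Z:=T_C\sharp Z=(Z-C)^{-1},\qquad\dd\hat Z=\hat s\hat s^t,\qquad\hat s=i(Z-C)^{-1}s.
\end{equation}
So the spin bundle does not change. If $Z$ and $s$ are real and $C\in\Sym_\R$, then $\hat Z^*=-\epsilon\hat Z\epsilon^t$ and $J\hat s=-i\hat Z^*\epsilon s=\epsilon\hat s$. Hence $\hat Z$ and $\hat s$ are real as well.

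We regard $\det(Z-C)$ as a holomorphic section of $\gamma_Z^*\mathcal O(1)$. Its zeros are the points where $\gamma_Z$ meets $\mathbf v^\perp$.

\begin{proposition}\label{prop-dress}
Suppose that $\gamma_Z$ is an immersion of degree $d$.
\begin{enumerate}
\item Away from the zeros of the section $\det(Z-C)$, the curve $\hat Z$ is a holomorphic immersion. At a simple zero, $\hat Z$ has a simple pole.
\item For $C$ outside a proper algebraic subset of $\Sym$, all these zeros are simple. Then $\hat Z$ has planar ends and $d$ poles. Such $C$ exist in $\Sym_\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $(\hat\xi_0,\hat\Xi,\hat\xi_4)$ be a local lift of the immersion $T_C\gamma_Z$. The section is $\hat\xi_0$, and $\hat Z=\hat\Xi/\hat\xi_0$. This gives the first claim. If $\hat\xi_0$ and $\hat\Xi$ vanish at the same point, then $\hat\xi_4\neq0$ there, and $\hat\xi_0=\det\hat\Xi/\hat\xi_4$ has a multiple zero. This gives the second.

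(2) Suppose that $\langle\mathbf v,\xi\rangle$ has a multiple zero at $p$. Then $\mathbf v$, $\xi(p)$ and $\xi'(p)$ span an isotropic subspace of $\C^5$, which has dimension at most two. As $\xi(p)$ and $\xi'(p)$ are independent, $[\mathbf v]$ lies on the tangent line of $\gamma_Z$ at $p$. The union of the tangent lines is an algebraic subset of $Q^3$ of dimension at most two. Finally, no proper algebraic subset of $\Sym$ contains $\Sym_\R$.
\end{proof}

\subsection{Ends which dress into planar ends}

Fix a spin bundle $S$, distinct points $p_1,p_2$, integers $a_1,a_2\geq2$, and a finite set $P\subset\Sigma\setminus\{p_1,p_2\}$. The set $P$ only serves to adjust the parity of the degree. For non-orientable $M$ we take $p_2=\mu(p_1)$, $a_1=a_2$ and $\mu(P)=P$. Put
\[
L_j=S(a_jp_j+P),\qquad E_j=\{\sigma\in H^0(L_j)\mid\sigma\text{ is planar at each point of }P\}.
\]

\begin{definition}
A pair $s\in E_1\oplus E_2$ is \emph{admissible} if the following hold.
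\begin{enumerate}
\item The forms $s_1^2$, $s_1s_2$, $s_2^2$ are exact.
\item As sections of $L_1$ and $L_2$, the spinors $s_1$ and $s_2$ have no common zero, and neither vanishes at $p_1$ or at $p_2$.
\end{enumerate}
\end{definition}

The point of the definition is that $s_1$ and $s_2$ have their high order poles at different points.

\begin{theorem}\label{th-ends}
Let $s$ be admissible and $\dd Z=ss^t$. Then $\gamma_Z$ is an immersion of degree
\[
d=2a_1+2a_2-2+|P|.
\]
\end{theorem}

\begin{proof}
Outside $P\cup\{p_1,p_2\}$, the curve $Z$ is holomorphic and $\dd Z\neq0$.

At a point of $P$ we have $Z=uu^t/z+O(1)$ with $u\neq0$. So $\det Z$ has at most a simple pole, and $z(1,Z,\det Z)$ is a local lift of $\gamma_Z$. Its first component is $z$. Hence $\gamma_Z$ is immersed at this point, which contributes $1$ to the degree.

At $p_1$ put $a=a_1$ and write
\[
s_1=(\alpha z^{-a}+\cdots)\sqrt{\dd z},\qquad s_2=(\beta+\cdots)\sqrt{\dd z},\qquad\alpha\beta\neq0.
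\]
Translations act linearly on $\C^5$, so we may assume that the Laurent series of $Z$ has no constant term. The leading terms are then
\[
Z_{11}\sim\frac{\alpha^2z^{1-2a}}{1-2a},\qquad Z_{12}\sim\frac{\alpha\beta z^{1-a}}{1-a},\qquad Z_{22}\sim\beta^2z,
\]
and therefore
\[
\det Z\sim-\frac{a^2\alpha^2\beta^2}{(2a-1)(a-1)^2}\,z^{2-2a}.
\]
So $(1,Z,\det Z)$ has a pole of order $2a-1$, attained by $Z_{11}$. The affine coordinate $\det Z/Z_{11}$ has a simple zero, and $\gamma_Z$ is immersed at $p_1$. The same argument applies at $p_2$.
\end{proof}

\section{On the period problem}

It remains to find admissible pairs. Put $E=E_1\oplus E_2$, $r=\dim E$, and
\[
\mathcal H=H^1(\Sigma\setminus\{p_1\},\C)\oplus H^1(\Sigma\setminus\{p_1,p_2\},\C)\oplus H^1(\Sigma\setminus\{p_2\},\C).
\]
Its dimension is $N=6g+1$. The forms $s_js_k$ have no residues on $P$, so there is a homogeneous quadratic map
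\[
\PP:E\to\mathcal H,\qquad\PP(s)=\big([s_1^2],[s_1s_2],[s_2^2]\big).
\]
Its zero set $X$ consists of the pairs for which $ss^t$ is exact. The treatment of periods as quadrics on a space of spinors goes back to Pirola \cite{Pirola} and to \cite{KS}. We need estimates which hold on every Riemann surface and for every spin bundle.

\subsection{The rank of the period forms}

\begin{lemma}\label{lem-rank}
Let $p,p'\in\Sigma$ be possibly equal points, let $m>4g$, and let $c$ be a non-zero class in $H_1(\Sigma\setminus\{p,p'\},\C)$. Then the pairing
\[
H^0(S(mp))\times H^0(S(mp'))\to\C,\qquad(\sigma,\sigma')\mapsto\int_c\sigma\sigma',
\]
has rank at least $m-5g$.
\end{lemma}

\begin{proof}
Put $l=m-4g$. Riemann--Roch gives $h^0(S(lp))\geq l$, and $h^0(S)\leq g$ because $\deg S=g-1$. So it suffices to show that no $\sigma\in H^0(S(lp))$ with an actual pole at $p$ lies in the left kernel. Suppose that $\sigma$ does.

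Let $\theta$ be a closed $1$-form with compact support in $\Sigma\setminus\{p,p'\}$ which is Poincar\'e dual to $c$. Then $\int_\Sigma\theta^{0,1}\wedge\sigma\sigma'=0$ for all $\sigma'\in H^0(S(mp'))$. By Serre duality,
\[
\theta^{0,1}\sigma=\bar\partial\tau
\]
for a smooth section $\tau$ of $S(-mp')$. As a section of $S$, it is holomorphic near $p$ and $p'$, and it vanishes to order at least $m$ at $p'$.

Put $u=\tau/\sigma$ and $\eta=\dd u-\theta$. On a small disc write $\theta=\dd\varphi$, with $\varphi=0$ on discs about $p$ and $p'$. Then $\tau_0=\tau-\varphi\sigma$ is holomorphic on the disc, and
\[
\sigma^2\eta=\sigma^2\,\dd(\tau_0/\sigma)
\]
is the Wronskian of $\sigma$ and $\tau_0$. Hence $\sigma^2\eta$ is a meromorphic quadratic differential. If it is not zero, its divisor is at least $(m-1)p'-(l+1)p$. That divisor has degree $4g-2>4g-4$, so $\eta=0$.

It follows that $u-\varphi$ is constant on each disc. So $u$ is smooth on $\Sigma$, it satisfies $\dd u=\theta$, and it is constant near $p$ and near $p'$. We have $u(p)=0$ because $\sigma$ has a pole at $p$. We have $u(p')=0$ because $\sigma$ has at most $g-1+l<m$ zeros. Thus $u$ has compact support in $\Sigma\setminus\{p,p'\}$, which contradicts $c\neq0$.
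\end{proof}

\subsection{Solutions without branch points}

Suppose for a moment that $M$ is non-orientable. Then $E_2=JE_1$, and the real pairs form a real form $E_\R=\{(\sigma,J\sigma)\mid\sigma\in E_1\}$ of $E$. By \eqref{eq-J}, $\PP$ restricts to a real quadratic map
\[
\PP_\R:E_\R\to\mathcal H_\R=\{(\alpha,\beta,-\alpha^*)\in\mathcal H\mid\beta^*=\beta\}.
\]
The real dimensions of these spaces are $r$ and $N$. A zero of a map is called \emph{regular} if the differential there is onto.

\begin{proposition}\label{prop-generic}
Assume that each $E_j\subset H^0(L_j)$ has no base points. Assume also that $\lambda\circ\PP$ has rank at least $2N+3$ for every non-zero linear form $\lambda$ on $\mathcal H$.
\begin{enumerate}
\item The set $X$ is irreducible of dimension $r-N$. The admissible regular zeros of $\PP$ form a non-empty Zariski open subset of $X$.
\item If $M$ is non-orientable and $\PP_\R$ has a regular zero, then there is a real admissible pair.
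\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $V\subset E$ be a subspace of codimension $e\leq2$. On $V$, each $\lambda\circ\PP$ has rank at least $2N+3-2e$. The critical set of $\PP|_V$ is the union of the kernels of these forms over $[\lambda]\in\C P^{N-1}$. So its dimension is at most $\dim V-N-4+2e$. Outside the critical set, $X\cap V$ is smooth of codimension $N$ in $V$. Hence
\begin{equation}\label{eq-dim}
\dim(X\cap V)\leq r-N-e.
\end{equation}

Take $e=0$. Then $X$, which contains $0$, is a complete intersection of dimension $r-N$. Its non-regular points have codimension at least four in $X$. By Serre's criterion $X$ is normal. It is a cone, hence connected, and so it is irreducible.

For $q\in\Sigma$, the pairs with $s_1(q)=s_2(q)=0$ form a subspace of codimension two. By \eqref{eq-dim}, the points of $X$ with a common zero somewhere on $\Sigma$ form an algebraic set of dimension at most $r-N-1$. The same bound holds for the intersection of $X$ with each of the four hyperplanes $s_j(p_k)=0$. So the non-admissible points of $X$ form an algebraic set $X'$ with $\dim X'\leq r-N-1$.

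(2) Near a regular zero of $\PP_\R$, the set $X\cap E_\R$ is a manifold of real dimension $r-N$. Since $E_\R$ is a real form of $E$, we have $\dim_\R(X'\cap E_\R)\leq\dim_\C X'<r-N$.
\end{proof}

\subsection{Real solutions}

Over $\R$ a large rank is not enough, since a period form could be definite. We use the following known lemma \cite[Chapter 20]{AS}. A proof is included in the appendix.

\begin{lemma}\label{lem-agr}
Let $Q:V\to\R^N$ be a homogeneous quadratic map on a finite-dimensional real vector space. Suppose that $\lambda\circ Q$ has negative index at least $N$ for every non-zero linear form $\lambda$. Then $Q$ has a regular zero.
\end{lemma}

\begin{proposition}\label{prop-exist}
Let $|P|\leq2$ and $m=\min(a_1,a_2)\geq18g+9$. Then the assumptions of Proposition \ref{prop-generic} hold. If $M$ is non-orientable, then $\PP_\R$ has a regular zero.
\end{proposition}

\begin{proof}
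By Riemann--Roch, the jet of a section of $L_j$ along $2P+q$ can be prescribed for any $q\in\Sigma$, provided that
\begin{equation}\label{eq-bpf}
a_j\geq g+1+|P|.
\end{equation}
So under \eqref{eq-bpf}, which holds here, $E_j$ has no base points.

A non-zero linear form on $\mathcal H$ gives
\[
\lambda\circ\PP(s)=\int_{c_{11}}s_1^2+\int_{c_{12}}s_1s_2+\int_{c_{22}}s_2^2,
\]
with some $c_{jk}\neq0$. The space $E_j$ contains $H^0(S(mp_j-P))$, which has codimension at most two in $H^0(S(mp_j))$. By Lemma \ref{lem-rank}, the $(j,k)$ block of $\lambda\circ\PP$ has rank at least
\[
m-5g-4\geq13g+5\geq2N+3.
\]

Now let $M$ be non-orientable. We check the hypothesis of Lemma \ref{lem-agr}. A non-zero real linear form on $\mathcal H_\R$ gives a real quadratic form on $E_1$,
\[
b(\sigma)=\re\int_c\sigma^2+h(\sigma,\sigma),\qquad h(\sigma,\sigma')=\int_{c'}\sigma\,J\sigma'.
\]
Here $(c,c')\neq(0,0)$, and $c'$ takes real values on classes with $\beta^*=\beta$. So $h$ is Hermitian. If $c'=0$, the negative index of $b$ equals the complex rank of $\int_c\sigma^2$, which exceeds $N$.

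Suppose that $c'\neq0$. Let $n_+$ and $n_-$ be the positive and negative indices of $h$ on $H^0(S(mp_1))$. Lemma \ref{lem-rank} gives $n_++n_-\geq m-5g$. Choose a non-zero $\sigma_0\in H^0(S(p_1+p_2))$ and put $\zeta=J\sigma_0/\sigma_0$. The polar divisor $D$ of $\zeta$ has degree at most $g+1$. From $J^2=-1$ we get $\zeta\zeta^*=-1$, and so
\[
h(\zeta\sigma,\zeta\sigma)=-h(\sigma,\sigma)\qquad\text{for }\sigma\in H^0(S(mp_1-D)).
\]
Multiplication by $\zeta$ maps this subspace injectively into $H^0(S(mp_1))$. Hence $n_-\geq n_+-g-1$, and $2n_-\geq m-6g-1\geq12g+8$.

Restricting to $H^0(S(mp_1-P))$ lowers $n_-$ by at most two. So $E_1$ contains a complex subspace $V$ of dimension $N$ on which $h$ is negative definite. Let $U\subset V$ be a real subspace on which $b\geq0$. Since $b(\sigma)+b(i\sigma)=2h(\sigma,\sigma)$, we have $U\cap iU=0$, and so $\dim_\R U\leq N$. Thus $b|_V$ has negative index at least $N$.
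\end{proof}

\subsection{Willmore surfaces with prescribed conformal structure}

\begin{theorem}\label{th-main}
Let $f:M\to\R^3$ be an immersion and let $n\geq36(3-\chi(M))$ be an integer. Put $d=n$ if $M$ is orientable, and $d=2n$ otherwise.
\begin{enumerate}
\item There is a real null curve $Z$ on $\Sigma$ such that $\gamma_Z$ is an immersion of degree $d$.
\item There is a complete conformal minimal immersion $x$ of $M$ minus $n$ points into $\R^3\setminus\{0\}$, with embedded planar ends, such that $y=-x/|x|^2$ extends to a conformal Willmore immersion of $M$. It has energy $4\pi n$ and is regularly homotopic to $f$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S$ be the spin bundle of Lemma \ref{lem-spin}. If $M$ is orientable, then $n\geq72g+36$. Write $n=2a_1+2a_2-2+|P|$ with $|P|\leq1$ and $|a_1-a_2|\leq1$. If $M$ is non-orientable, then $n\geq36g+72$. Take $a_1=a_2=\lceil n/2\rceil$, with $P$ empty for odd $n$ and $P=\{q,\mu(q)\}$ for even $n$. In both cases
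\[
\min(a_1,a_2)\geq18g+9,\qquad2a_1+2a_2-2+|P|=d.
\]

Propositions \ref{prop-generic} and \ref{prop-exist} give a real admissible pair $s$. Let $Z$ be a real primitive of $ss^t$. Then (1) follows from Theorem \ref{th-ends}.

By Proposition \ref{prop-dress} there is $C\in\Sym_\R$ such that $\hat Z=T_C\sharp Z$ has planar ends and $d$ poles. By \eqref{eq-dress}, $\hat Z$ is real and comes from a real pair of spinors of $S$. Let $x$ be a translate of $\re F(\hat Z)$ which omits the origin. Then (2) follows from Theorem \ref{th-bryant} and Lemma \ref{lem-spin}.
\end{proof}

\section{Examples of Willmore spheres and projective planes}

In this section $\Sigma=\C\cup\{\infty\}$. Then $N=1$, and the only period condition is $\Res_{p_1}s_1s_2=0$.

\subsection{A sphere with nine ends}

The least odd number $n>1$ of planar ends on a sphere is nine \cite{BrNotes,PX,Heller}. Theorem \ref{th-ends} gives a short construction of this known case.

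\begin{example}
Take $p_1=0$, $p_2=1$, $P=\{\infty\}$, $(a_1,a_2)=(3,2)$, and
\[
s_1=(1+3z^{-2}-2z^{-3})\sqrt{\dd z},\qquad s_2=(z-1)^{-2}\sqrt{\dd z}.
\]
Since $(z-1)^{-2}=1+2z+3z^2+\cdots$, the residue is $3\cdot2-2\cdot3=0$. The spinor $s_1$ does not vanish at $1$ and has a pole at $\infty$, while $s_2$ has no finite zero. So the pair is admissible, and a generic dressing gives a Willmore sphere of energy $36\pi$.
\end{example}

\subsection{The energies of Willmore projective planes}

Let $\mu(z)=-1/\bar z$. The equations \eqref{eq-J} hold for
\[
J(\varphi\sqrt{\dd z})=i\tilde\varphi\sqrt{\dd z},\qquad\tilde\varphi(z)=z^{-1}\overline{\varphi(-1/\bar z)}.
\]
For a real pair $(\sigma,J\sigma)$ the period condition is $h(\sigma,\sigma)=0$, where $h$ is the Hermitian form
\[
h(\sigma,\sigma')=-i\Res_{p_1}\sigma\,J\sigma'
\]
on $E_1$. The rank of $\PP$ is twice the rank of $h$.

\begin{lemma}\label{lem-gram}
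Let $P=\{0,\infty\}$ and $p_1\in\C\setminus\{0\}$.
\begin{enumerate}
\item If $a_1=2$, then $h$ is positive definite.
\item If $a_1=3$ and $p_1=1$, then $h$ has signature $(2,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\neq0$ put
\[
\varphi_w(z)=\frac1{z-w}-\frac1z+\frac1w,\qquad k(t)=1+\frac1t-\frac1{1+t}.
\]
The spinor $\varphi_w\sqrt{\dd z}$ is planar at $0$ and $\infty$, and $\tilde\varphi_w(z)=k(z\bar w)$. A spinor $(\alpha/z+\beta)\sqrt{\dd z}$ is planar at both points only if it is zero. Hence $E_1$ has the basis
\[
(w\partial_w)^j\varphi_w\big|_{w=p_1}\sqrt{\dd z},\qquad0\leq j<a_1.
\]

For $w,w'$ near $p_1$, integration over a fixed small circle about $p_1$ gives
\[
\frac1{2\pi i}\oint\varphi_w\tilde\varphi_{w'}\,\dd z=k(w\bar w').
\]
Differentiating, we find that the Gram matrix of $h$ is $(k_{j+l})$, where $k_j=(t\partial_t)^jk$ is evaluated at $t=|p_1|^2$. We have
\[
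k_0=\frac1t+\frac t{1+t},\qquad k_1=-\frac1t+\frac t{(1+t)^2},\qquad k_2=\frac1t+\frac{t(1-t)}{(1+t)^3}.
\]
So $k_0>0$ and
\[
k_0k_2-k_1^2=\frac{4t^2+7t+4}{(1+t)^4}>0,
\]
which proves (1). At $t=1$ we have $(k_0,\dots,k_4)=(\frac32,-\frac34,1,-\frac98,1)$. The $3\times3$ Gram determinant is $-\frac{35}{128}$, which proves (2).
\end{proof}

\begin{theorem}\label{th-rp2}
Every Willmore immersion $\R P^2\to\SSS^3$ has energy $4\pi n$ for an integer $n$ with $n=3$ or $n\geq5$. All these values occur.
\end{theorem}

\begin{proof}
\emph{Existence.} The odd values are due to Kusner \cite{Kusner}, and we recover them first. Take $P=\emptyset$, $p_1=\infty$ and $a_1=m$. Then $E_1$ consists of the spinors $\sum_{j<m}c_jz^j\sqrt{\dd z}$, and $h=-\sum(-1)^j|c_j|^2$. For $m=2$, the spinor $\sigma=(1+z)\sqrt{\dd z}$ has $J\sigma=i(z-1)z^{-2}\sqrt{\dd z}$, and the pair is admissible. For $m\geq3$, the form $h$ is indefinite of rank at least three.

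For the even values take $P=\{0,\infty\}$, $p_1=1$ and $a_1=m\geq3$. By Lemma \ref{lem-gram}(2), $h$ is again indefinite of rank at least three.

In both cases with $m\geq3$, condition \eqref{eq-bpf} holds, $\PP$ has rank at least six, and $\PP_\R$ has a regular zero. Proposition \ref{prop-generic} gives a real admissible pair. We dress it as in the proof of Theorem \ref{th-main}. This gives $n=2m-1$ for all $m\geq2$, and $n=2m$ for all $m\geq3$.

\emph{Non-existence.} Let $y:\R P^2\to\SSS^3$ be a Willmore immersion. Its lift to $S^2$ is not totally umbilic, because $\R P^2$ does not immerse in $S^2$. By Theorem \ref{th-bryant} we may assume that the lift is $x=\re F(Z)$, where $Z$ has planar ends and $2n$ poles. Then $W(y)=4\pi n$, and $\gamma_Z$ is an immersion of degree $2n$.

Since $x\circ\mu=x$, we can add a constant to make $Z$ real. The form $\dd Z$ has even order at every point, so $\dd Z=ss^t$ for a pair of spinors. Reality gives $Js=\pm\epsilon s$. After the reflection $s_2\mapsto-s_2$ if necessary, $s$ is real.

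We first find a real point on a tangent line of $Z$. Let $x^\dagger=\im F(Z)$ be the conjugate surface, and let $\nu$ be its unit normal. As in \cite{MR}, consider the support function $u=x^\dagger\cdot\nu$. It satisfies $\Delta u+|\dd\nu|^2u=0$. At an end, $x^\dagger=\im(a/z)+O(1)$ and $\nu=\nu_0+O(z)$ with $a\cdot\nu_0=0$. So $u$ is bounded, and it extends smoothly to $S^2$. Then $\int u|\dd\nu|^2=0$, and $u$ has infinitely many zeros. The proper immersion $x^\dagger$ has only finitely many zeros.

Hence there is a point $p$, not an end, at which $x^\dagger(p)$ is a non-zero tangent vector. Write $x^\dagger(p)=\im F(\kappa Z'(p))$ with $\kappa\neq0$. Then $C=Z(p)-\kappa Z'(p)$ lies in $\Sym_\R$. After a translation and a rotation by $SU(2)$, we may assume that $C=0$ and $s_2(p)=0$. Then $Z_{11}(p)\neq0$ and $Z_{12}(p)=Z_{22}(p)=0$.

Let $l\geq1$ be the order of $s_2$ at $p$. The orders of $Z_{12}$, $Z_{22}$ and $\det Z$ at $p$ are $l+1$, $2l+1$ and $2l+1$. The section $\det Z$ has $2n$ zeros, and its divisor is invariant under $\mu$. So $n\geq2l+1\geq3$.

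Suppose that $n=4$. Then $l=1$, and there are two further zeros $q$ and $\mu(q)$, both simple. By a rotation of the domain we take $q=0$. Now dress $Z$ to $\hat Z=Z^{-1}$. By \eqref{eq-dress},
\[
\hat s_1=i\,\frac{Z_{22}s_1-Z_{12}s_2}{\det Z},\qquad\hat s_2=i\,\frac{Z_{11}s_2-Z_{12}s_1}{\det Z}.
\]
At $p$, the spinor $\hat s_1$ is holomorphic and $\hat s_2$ has a double pole. It follows that $\hat s_2=J\hat s_1$ is holomorphic at $\mu(p)$. By Proposition \ref{prop-dress}(1), $\hat s_2$ is planar at $0$ and $\infty$, and has no other poles.

So $\hat s_2$ is a non-zero element of $E_1$ for $p_1=p$, $a_1=2$ and $P=\{0,\infty\}$. But $\hat s_2\,J\hat s_2=-\dd\hat Z_{12}$ has no residue. This contradicts Lemma \ref{lem-gram}(1).
\end{proof}

\section{Remarks on Willmore deformations and on other ambient spaces}

A dressing deforms a Willmore surface within its conformal class. The irreducibility in Proposition \ref{prop-generic} lets us deform the conformal class as well.

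\begin{theorem}
Let $M$ be orientable of genus $g\geq1$, and let $n\geq72g+36$. There is a smooth family of Willmore immersions $M\to\SSS^3$ of energy $4\pi n$, parametrized by a connected manifold, whose conformal structures fill Teichm\"uller space. In particular, any two points of Teichm\"uller space are joined by a Willmore deformation.
\end{theorem}

\begin{proof}
Choose $a_1$, $a_2$ and $|P|$ as in Theorem \ref{th-main}. Let $\mathcal T$ be the Teichm\"uller space of genus $g$ with marked points $p_1$, $p_2$ and $P$. It is contractible. So its universal curve is smoothly trivial, and a spin bundle on one fibre extends to the whole family. Since $H^1(L_j(-2P))=0$, the spaces $E_j$ form vector bundles over $\mathcal T$. The period map depends smoothly on $t\in\mathcal T$.

Let $\mathcal B$ be the set of triples $(t,s,Z)$ such that $s$ is an admissible regular zero of $\PP$ over $t$, $\dd Z=ss^t$, and the section $\det Z$ has only simple zeros. Apart from the equations $\PP(s)=0$ and $\dd Z=ss^t$, these conditions are open. By the implicit function theorem, $\mathcal B$ is a manifold and $\mathcal B\to\mathcal T$ is a submersion.

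By Propositions \ref{prop-dress}, \ref{prop-generic} and \ref{prop-exist}, each fibre is a non-empty Zariski open subset of the irreducible variety $X\times\Sym$. So the fibres are connected, and hence so is $\mathcal B$. Each $Z^{-1}$ has planar ends and $n$ poles. By \eqref{eq-ext}, its Willmore immersion depends smoothly on $(t,s,Z)$.
\end{proof}

As in \cite{WW}, the type of the vector $\mathbf v$ selects the ambient space. So far $\mathbf v$ was null. A non-null vector leads to the surfaces with \emph{smooth ends} of Bohle and Peters \cite{BP}. These are ends across which the surface extends as an immersion into the closed Poincar\'e ball.

\begin{corollary}
Let $\Sigma$ be a compact Riemann surface of genus $g$, and let $n\geq72g+36$. Then $\Sigma$ minus $n$ suitable points admits a complete conformal immersion into $\hh^3$ with mean curvature one and smooth ends.
\end{corollary}

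\begin{proof}
Let $\gamma$ be the immersed curve of Theorem \ref{th-main}(1). Choose a non-null $\mathbf v$ such that $\mathbf v^\perp$ is transverse to $\gamma$. Take linear coordinates $(\xi_0,\Gamma)$ on $\C^5$, with $\Gamma=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$, in which the quadratic form is $\det\Gamma-\xi_0^2$ and $\mathbf v^\perp=\{\xi_0=0\}$. Away from $n$ points, $G=\Gamma/\xi_0$ is a holomorphic immersion into $SL(2,\C)$ with $\det G'=0$. By \cite{Br87}, $G\bar G^t$ is a conformal immersion into $\hh^3$ with mean curvature one.

At an end, use $z=\xi_0$ as a coordinate. Then $\det\Gamma=z^2$ and $\det\Gamma'=1$. Multiplying by constants in $SL(2,\C)$ on the left and $SU(2)$ on the right, we may assume that $\Gamma(0)=\mathrm{diag}(0,1)$. Then $a'(0)=0$ and $b'(0)c'(0)=-1$. In the upper half-space model the surface is
\[
\frac{(a\bar c+b\bar e,\ |z|^2)}{|c|^2+|e|^2}=(b'(0)z,\ 0)+O(|z|^2).
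\]
This is a smooth immersion at $z=0$. It tends to the ideal boundary, so the end is complete.
\end{proof}

The compact real form of $O(5,\C)$ leads to hypersurfaces of $\SSS^4$. The construction below is known (compare \cite{DG,Ram}). Theorem \ref{th-main} supplies the unbranched curves that it needs.

\begin{corollary}
Let $n\geq72g+36$. The circle bundle of Euler number $-n$ over the closed orientable surface of genus $g$ admits a minimal immersion into $\SSS^4$ with zero Gauss--Kronecker curvature.
\end{corollary}

\begin{proof}
Take $\gamma$ as above, and coordinates in which the quadratic form is $\sum\xi_j^2$. Let $\Psi(w,z)=w\,\xi(z)$ be the tautological map from $\gamma^*\mathcal O(-1)$, minus its zero section, to $\C^5$. It is a holomorphic immersion with isotropic tangent planes. So $\re\Psi$ is an immersion, and it induces the K\"ahler metric $\frac12|\dd\Psi|^2$. Holomorphic functions are harmonic for a K\"ahler metric, and thus $\re\Psi$ is a minimal cone in $\R^5$. Its link $\{|\Psi|^2=2\}$ is the required circle bundle. The normal is constant along the fibres, so the Gauss--Kronecker curvature vanishes.
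\end{proof}

\section{Appendix: Proof of Lemma \ref{lem-agr}}

We use induction on $N$, the case $N=0$ being trivial. Let $B$ be the symmetric bilinear map with $Q(v)=B(v,v)$. After passing to a quotient of $V$, we may assume that $B(v,\cdot)\neq0$ for every $v\neq0$. Put $K_v=\ker B(v,\cdot)$. Its codimension is at most $N$.

We first show that $Q$ has a non-trivial zero. Suppose not. Let $v$ minimize $|Q|$ on the unit sphere of some Euclidean norm. For $w\in K_v$, choose the sign of $t$ so that $|v+tw|\geq1$. Then
\[
|Q(v)+t^2Q(w)|=|Q(v+tw)|\geq|Q(v)|.
\]
Letting $t\to0$ gives $Q(v)\cdot Q(w)\geq0$. So the form $Q(v)\cdot Q$ is non-negative on $K_v\oplus\R v$, which has codimension at most $N-1$. This contradicts the hypothesis.

Now let $v\neq0$ be a zero of $Q$, and put $I=B(v,V)\neq0$. The codimension of $K_v$ is $\dim I$. So the induced quadratic map $K_v\to\R^N/I$ satisfies the hypothesis with $N-\dim I$ in place of $N$. By induction it has a regular zero. It follows that
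\[
\Theta_0:K_v\times V\to\R^N,\qquad\Theta_0(w,u)=Q(w)+2B(v,u),
\]
has a regular zero. For $t\neq0$ we have
\[
\Theta_t(w,u):=t^{-2}Q(v+tw+t^2u)=\Theta_0(w,u)+2tB(w,u)+t^2Q(u).
\]
By the implicit function theorem, $\Theta_t$ has a regular zero $(w,u)$ for small $t\neq0$. Then $v+tw+t^2u$ is a regular zero of $Q$. \qed

\end{document}
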